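\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{DEF}[THM]{Definition}
\newtheorem{RMK}[THM]{Remark}
\newtheorem*{THM*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\rr}{\mathbf{r}}

\title[Classification of $2$-bridge knots]{The one-row colored $\mathfrak{sl}_N$ Jones polynomials classify $2$-bridge knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Yuasa expanded twists of clasped strands in $A_1$ and $A_2$ web spaces as sums over lattice paths.
We carry out this expansion for $\mathfrak{sl}_N$ and take a limit in which the color and the rank grow together.
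For a $2$-bridge knot the limit is an algebraic function, and its conjugates specialize to Reidemeister torsions of the double branched cover.
We deduce that the one-row colored $\mathfrak{sl}_N$ Jones polynomials classify $2$-bridge knots.
In particular, finite type invariants distinguish any two $2$-bridge knots.
\end{abstract}
\maketitle

\section{Introduction}
Since Birman and Lin~\cite{BL93} showed that quantum invariants expand into finite type invariants, it has been a basic problem to decide whether these invariants distinguish knots (see \cite{BN95, Oh02}).
The answer is affirmative for braids~\cite{BN96}.
For knots the problem is open, and it is natural to ask it for a family whose classification is known.

The $2$-bridge knots were classified by Schubert~\cite{Sch56}.
They are distinguished by their double branched covers, hence by Reidemeister torsion~\cite{Rei35}, and also by their Riley polynomials~\cite{KM17}.
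The usual link polynomials do not suffice.
Kanenobu~\cite{Ka89} constructed arbitrarily many $2$-bridge knots with the same HOMFLY-PT polynomial, and further coincidences are listed in \cite{KaS93}.
Finite type invariants of bounded order do not suffice either~\cite{St03}.

Much is known about the colored invariants of these knots.
Masbaum~\cite{Ma03} gave a twist formula for the Kauffman bracket.
Yuasa~\cite{Yu17} resolved a twist one strand at a time and summed the result over lattice paths, which gave the $\mathfrak{sl}_2$ and one-row $\mathfrak{sl}_3$ polynomials of all $2$-bridge links.
Formulas for the colored HOMFLY-PT polynomials appear in \cite{Kaw16, We16}.
They were put in quiver form by Sto\v{s}i\'c and Wedrich~\cite{SW21} and interpreted geometrically by Higgins~\cite{Hi26}, and their tails were recently studied in \cite{BGHPZ26}.
To our knowledge, however, it has not been determined whether these invariants, or even all finite type invariants together, recover the knot.

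We prove that they do.

\begin{THM*}
Two $2$-bridge knots with the same one-row colored $\mathfrak{sl}_N$ Jones polynomials, for all colors and all $N\geq 2$, are isotopic.
Hence two $2$-bridge knots with the same rational finite type invariants are isotopic.
\end{THM*}

The proof starts from Yuasa's lattice path expansion.
Let $P_K(n,N)$ be the invariant of color $n$ and rank $N$.
We show that $P_K(n,N)/P_K(n,N+1)$ has a formal limit as $q\to1$ with $x=q^n$ and $a=q^N$ fixed, and that this limit is algebraic in $a$ and $x$.
Such limits were proposed in \cite{AV12, FGS13}.
At $(a,x)=(1,-1)$ the defining equation can be solved by roots of unity.
The branch given by the knot polynomials corresponds to the root $1$, which says nothing about the knot.
The main step is to show, by reduction modulo the prime factors of the determinant, that enough other branches are conjugate to it.
A specialization to dihedral representations was used in a similar spirit by L\^e~\cite{Le06} for the $\mathfrak{sl}_2$ character variety.

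Section~2 fixes notation.
Section~3 contains the twist formula and the resulting state sum.
In Section~4 we construct the limit and describe it by a recursion, which we solve near $(1,-1)$ in Section~5.
The theorem is proved in Section~6.

\section{Preliminaries}
This section collects the facts on clasps and $2$-bridge knots that we need.

\subsection{The $q$-Pochhammer symbol}
Put $(y)_m=\prod_{i=0}^{m-1}(1-yq^i)$ for $m\geq0$ and $(y)_m=1/(yq^m)_{-m}$ for $m<0$.
Thus $1/(q)_m=0$ for $m<0$.
The sum of $q^{\text{area}}$ over all monotone lattice paths across an $r\times s$ rectangle is $(q)_{r+s}/((q)_r(q)_s)$ (see \cite[Lemma~3.2]{Yu17}).

\subsection{Clasps and one-row colored polynomials}
We work with framed oriented tangles over $\Q(A,v)$, modulo the relation $L_+-L_-=(v-v^{-1})L_0$.
A positive curl contributes $A$, and a trivial circle contributes $(A-A^{-1})/(v-v^{-1})$.
Put
\[
q=v^2,\qquad a=A^2,\qquad b^{1/2}=A/v,\qquad \Delta_n=b^{-n/2}\frac{(a)_n}{(q)_n}.
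\]
The \emph{clasp} on $n$ parallel strands is the symmetrizer of the Hecke algebra.

\begin{LEM}[see \cite{AM98}]\label{clasp}
The clasp is idempotent and absorbs smaller clasps.
It absorbs an adjacent positive or negative crossing with the factor $v$ or $v^{-1}$, and a positive curl of all its strands with the factor $A^nv^{n(n-1)}$.
Closing $n-k$ of its strands gives $\Delta_n/\Delta_k$ times the clasp on $k$ strands.
\end{LEM}

Let $P_n(K;a,q)$ be the value of the clasped $n$-parallel of a $0$-framed knot $K$, divided by $\Delta_n$.
Then $P_n(K;q^N,q)$ is the one-row colored $\mathfrak{sl}_N$ Jones polynomial.
For $q=e^{\hbar}$, its coefficients as a series in $\hbar$ are finite type invariants~\cite{BL93}.

\subsection{$2$-bridge knot diagrams}
Let $T$ denote the operation that adds a right-handed full twist at the right side of a four-ended tangle, and let $\tilde T$ do the same at the bottom.
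We call $T^{\pm1}$ \emph{horizontal} and $\tilde T^{\pm1}$ \emph{vertical}.
Every $2$-bridge knot $K$ is obtained from two horizontal arcs by applying a word
\[
g_c\cdots g_1=\tilde T^{h_l}\cdots\tilde T^{h_2}T^{h_1}\qquad(l\geq2\text{ even},\ h_j\neq0,\ g_i\in\{T^{\pm1},\tilde T^{\pm1}\})
\]
and then joining the two left ends and the two right ends (see \cite[Lemma~5.1]{Yu17}).
The two strands of each twist are antiparallel.
We assign matrices by
\[
T\mapsto\begin{pmatrix}1&0\\2&1\end{pmatrix},\qquad
\tilde T\mapsto\begin{pmatrix}1&-2\\0&1\end{pmatrix},\qquad
g_c\cdots g_1\mapsto\begin{pmatrix}\alpha&\gamma\\ \beta&\delta\end{pmatrix}.
\]
Let $(\alpha_i,\beta_i)$ be the first column of the matrix of $g_i\cdots g_1$.
By induction, $|\beta_i|<|\alpha_i|$ at the start of each horizontal block, and $|\alpha_i|<|\beta_i|$ at the start of each vertical block.
Moreover $\alpha\equiv1\pmod 4$, $|\alpha|>1$, and $\beta$ is even and prime to $\alpha$.
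The tangle has Conway fraction $\beta/\alpha$, so the following holds.

\begin{LEM}[Schubert~\cite{Sch56}]\label{schubert}
If two such words satisfy $\alpha'=\alpha$ and $\beta'\equiv\beta^{\pm1}\pmod{\alpha}$, then the two knots are isotopic.
\end{LEM}

\section{Twist formulas}
In this section we apply the method of \cite[Section~3]{Yu17} to $\mathfrak{sl}_N$.
The result agrees with the formulas there for $N=2,3$ up to normalization; compare also \cite{Kaw16, SW21}.

Place four clasps of size $n$ at the corners of a square, with alternating orientations.
Let $W_k$ be the web with $k$ strands along the top and the bottom, and $n-k$ strands along each side.
We let $T$ act on such webs as the full twist of the whole band of $2n$ strands.
That is, we twist the two bundles and also add a positive curl to each.
This does not change the writhe of the underlying knot.

\begin{PROP}[full twist formula]\label{twist}
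\[
TW_k=\sum_{j=0}^k b^{(k+j)/2}q^{j^2}\frac{(q^{j+1})_{k-j}^2}{(q)_{k-j}}\,W_j.
\]
\end{PROP}
\begin{proof}
Clasps and turnbacks slide through the twist of a band.
So it suffices to twist the $k+k$ through strands.
Their curls give $A^{2k}v^{2k(k-1)}$.

Consider first one strand twisting around $j$ clasped antiparallel strands.
All crossings are negative.
Switch, one after another, the $j$ crossings at which the single strand is on top.
The $r$-th smoothing leaves a turnback, a negative curl, and $2(r-1)$ negative crossings that the clasps absorb.
So the twist equals the identity plus the turnback multiplied by
\[
-(v-v^{-1})A^{-1}\sum_{r=1}^{j}v^{-2(r-1)}=A^{-1}v^{1-2j}(1-q^j).
\]
Now apply this to one strand of a clasped bundle of $i$ strands.
In the first term that strand leaves the twist.
In the second term it turns back, and the clasps absorb $2(i-1)$ more negative crossings.

Let the lattice point $(r,s)$ stand for the web in which $r$ strands have left the twist and $s$ have turned back, so that $i=k-r-s$ and $j=k-s$.
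The step to $(r+1,s)$ has weight $1$.
The step to $(r,s+1)$ has weight $A^{-1}v^{3-4(k-s)+2r}(1-q^{k-s})$.
Hence moving a path across one box multiplies its weight by $q$.
The endpoint $(j,k-j)$ stands for $W_j$.
The path to it that takes all steps of the second kind first has weight $A^{j-k}v^{k-j-2k^2+2j^2}(q)_k/(q)_j$.
Multiplying by $(q)_k/((q)_j(q)_{k-j})$ and by the curl factor gives the formula.
\end{proof}

We write $\tilde k=n-k$ for any index $k$.

\begin{PROP}\label{sum}
We have
\begin{equation}\label{statesum}
P_n(K;a,q)=\sum_{k_1,\dots,k_c}\frac{(aq^{k_c})_{n-k_c}}{(q^{k_c+1})_{n-k_c}}\prod_{i=1}^c\omega_i(k_{i-1},k_i).
\end{equation}
Here $k_0=n$ and $0\leq k_i\leq n$, horizontal steps satisfy $k_i\leq k_{i-1}$, and vertical steps satisfy $k_i\geq k_{i-1}$.
With $m=|k-j|$, the weight $\omega_i(k,j)$ is
\begin{align*}
T&:\ b^{j}q^{j^2}\frac{(q^{j+1})_m^2}{(q)_m},&
T^{-1}&:\ (-1)^mb^{-k}q^{\binom m2-k^2}\frac{(q^{j+1})_m^2}{(q)_m},\\
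\tilde T&:\ b^{\tilde k}q^{\tilde j^2}\frac{(q^{\tilde j+1})_m^2}{(q)_m},&
\tilde T^{-1}&:\ (-1)^mb^{-\tilde j}q^{\binom m2-\tilde k^2}\frac{(q^{\tilde j+1})_m^2}{(q)_m}.
\end{align*}
\end{PROP}
\begin{proof}
The formula for $T^{-1}$ is Proposition~\ref{twist} with $A$ and $v$ inverted.
A quarter turn exchanges $T$ with $\tilde T$ and $W_k$ with $W_{n-k}$.
The weights above are the resulting matrix entries with respect to the webs $b^{-k/2}W_k$.
We start from $W_n$, and by Lemma~\ref{clasp} the closure of $W_k$ is $\Delta_n^2/\Delta_k$.
\end{proof}

\section{The planar limit}
In this section we let $n$ and $N$ tend to infinity in \eqref{statesum}.
All arguments are formal, so no analytic estimate is needed.

\subsection{Existence of the limit}
Replace $q^n$ by an indeterminate $x$.
We record a path by its step lengths $\m=(m_1,\dots,m_c)\in\Z_{\geq0}^c$, with no restriction on the $k_i$.
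Each $\tilde k_i$ is an integral linear form in $\m$.
Put $U_i=q^{k_i}=xq^{-\tilde k_i}$.
Let $\wt(\m)\in\Q(q,a,x)$ be the summand of \eqref{statesum} divided by the summand at $\m=0$.
For variables $t=(t_1,\dots,t_c)$ and a Laurent polynomial $g$ in $q,a,x,U_1,\dots,U_c$, define
\[
F(t)=\sum_{\m}\wt(\m)t^{\m},\qquad
\langle g\rangle=\frac1{F(t)}\sum_{\m}g\,\wt(\m)t^{\m}.
\]
We substitute
\[
q=e^{\hbar},\qquad x=e^{\nu},\qquad a=e^{\lambda},\qquad \nu=n\hbar,\qquad\lambda=N\hbar.
\]

\begin{LEM}\label{poly}
We have $\wt(\m)\in\hbar^{|\m|}\Q[n,N][[\hbar]]$.
The sum \eqref{statesum}, extended over all $\m$, is a series $P_K(n,N)\in1+\hbar\Q[n,N][[\hbar]]$ whose value at positive integers $n,N$ with $N\geq2$ is $P_n(K;q^N,q)$.
\end{LEM}
\begin{proof}
If some $\tilde k_i$ is negative, a vertical step contains the factor $1-q^0$, and the weight vanishes.
Otherwise, each factor $1-q^r$ with $k_c<r\leq n$ in the denominator of \eqref{statesum} occurs squared in the numerator of some horizontal step.
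After cancelling these, we have $2|\m|$ factors in the numerator, each divisible by $\hbar$, over the denominator $\prod_i(q)_{m_i}$.
This proves the first claim.
If $n$ is a positive integer and the path goes below $0$, a factor $1-q^0$ survives the cancellation.
This proves the second claim.
\end{proof}

The next proof follows the usual argument for ratios of quiver generating series (compare \cite{KS11}).

\begin{LEM}\label{limit}
We have $\langle g\rangle\in\Q[t][[\hbar,\nu,\lambda]]$.
Put $u_i=\langle U_i\rangle|_{\hbar=0}$, where $\nu$ and $\lambda$ are kept fixed.
Then $\langle g\rangle|_{\hbar=0}$ is the value of $g$ at $q=1$ and $U_i=u_i$.
\end{LEM}
\begin{proof}
It suffices to treat the ratios $R_{\rr}=F(q^{\rr}t)/F(t)$ for $\rr\in\Z^c$.
They satisfy
\begin{equation}\label{cocycle}
R_{\rr+\rr'}(t)=R_{\rr}(q^{\rr'}t)R_{\rr'}(t).
\end{equation}
Temporarily replace $(q^{\tilde j+1})_m$ by $(\tau q^{\tilde j+1})_m$ in the vertical weights, where $\tau$ is a new variable.
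Let $\mathbf e_i$ be the $i$-th unit vector.
Then $(1-q^{m_i+1})\wt(\m+\mathbf e_i)/\wt(\m)$ is a signed monomial in $q,a,x,q^{m_1},\dots,q^{m_c}$ times a fixed finite product of factors
\[
(1-\tau q^{\ell})^{\pm1},\qquad(1-xq^{\ell})^{\pm1},\qquad(1-axq^{\ell})^{\pm1},
\]
where each $\ell$ is an integral affine function of $\m$.
Expand in powers of $x$ and $\tau$, and sum over $\m$.
We obtain
\[
R_{\mathbf e_i}=1-t_i\sum_{\rr}c_{i,\rr}R_{\rr},\qquad c_{i,\rr}\in\mathcal R=\Z[q^{\pm1},a^{\pm1}][[x,\tau]][x^{-1}],
\]
and the sum converges $(x,\tau)$-adically in each degree in $t$.
By this equation, \eqref{cocycle} and induction on the degree in $t$, all coefficients of all $R_{\rr}$ lie in $\mathcal R$.

Each coefficient is also a polynomial in $\tau,a^{\pm1},x^{\pm1}$ over $\Q(q)$, divided by factors $1-xq^j$ and $1-axq^j$.
Its numerator therefore has coefficients in $\Z[q^{\pm1}]$.
Now put $\tau=1$.
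Each coefficient becomes a power series in $\hbar,\nu,\lambda$ divided by linear forms $\nu+j\hbar$ and $\nu+\lambda+j\hbar$.

On the other hand, Lemma~\ref{poly} gives $R_{\rr}\in\Q[t,n,N][[\hbar]]$.
So its homogeneous components in $\hbar,\nu,\lambda$ are polynomial in $t$ and have only powers of $\hbar$ in their denominators.
Hence they have no denominators at all.
Finally, \eqref{cocycle} shows that $\rr\mapsto R_{\rr}|_{\hbar=0}$ is multiplicative.
\end{proof}

Replacing $a$ by $qa$ multiplies the first factor of the summand of \eqref{statesum} by $(1-ax)/(1-aU_c)$.
It multiplies $\omega_i$ by
\begin{equation}\label{mu}
\mu_i=U_i,\quad U_{i-1}^{-1},\quad x/U_{i-1},\quad U_i/x
\qquad\text{for}\qquad g_i=T,\quad T^{-1},\quad\tilde T,\quad\tilde T^{-1},
\end{equation}
respectively, where $U_0=x$.
So $(1-ax)P_K(n,N)/P_K(n,N+1)$ is the average of $(1-aU_c)/(\mu_1\cdots\mu_c)$ at $t=(1,\dots,1)$, taken with the weights for $N+1$.
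The change $N\mapsto N+1$ is $\lambda\mapsto\lambda+\hbar$, and it has no effect at $\hbar=0$.
By Lemma~\ref{limit} we may define the following.

\begin{DEF}\label{defD}
The \emph{planar ratio} of $K$ is
\[
D_K=\left.(1-ax)\frac{P_K(n,N)}{P_K(n,N+1)}\right|_{\hbar=0}\in\Q[[\nu,\lambda]].
\]
\end{DEF}

It is determined by the one-row colored Jones polynomials of $K$, and it equals $1-ax$ times a unit.

\subsection{A recursion for the limit}
Consider the surface
\begin{equation}\label{surface}
s\tilde s=a(1-u)^2(1-\tilde u)^2,\qquad u\tilde u=x.
\end{equation}
Define a birational map $T_t$ of it by
\begin{equation}\label{map}
u'=\frac{u}{1-ts},\qquad s'=au'^2s,
\end{equation}
and define $\tilde T_t$ by exchanging the letters with and without a tilde.
Start at $(u_0,s_0,\tilde s_0)=(x,\sigma,0)$ and apply the maps corresponding to $g_1,\dots,g_c$, with parameters $t_1,\dots,t_c$.
We call the resulting sequence of points the \emph{orbit} of $\sigma$.

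The orbit has coordinates in $\Q[t][[\nu,\lambda,\sigma]]$, with $u_i$ of constant term $1$ and $s_i,\tilde s_i$ of constant term $0$.
Indeed, $T_t$ gives
\[
\tilde s'=\frac{(1-u-ts)^2(1-\tilde u+t\tilde us)^2}{u^2s}.
\]
By \eqref{surface}, this is $\tilde s/(au^2)$ plus a polynomial in $u^{-1},u,\tilde u,s,t$.
The other three maps are treated in the same way.

\begin{PROP}\label{orbit}
Put all $t_i=1$.
There is a series $\sigma^*\in\Q[[\nu,\lambda]]$ without constant term whose orbit satisfies
\begin{gather}
s_c=(1-u_c)(1-au_c),\qquad(1-au_c)\tilde s_c=a(1-u_c)(1-\tilde u_c)^2,\label{end}\\
D_K=\frac{1-au_c}{\mu_1\cdots\mu_c}.\label{Dorbit}
\end{gather}
Here $\mu_i$ is given by \eqref{mu} with $u$ in place of $U$.
\end{PROP}
\begin{proof}
We keep $t$ variable at first and take the $u_i$ of Lemma~\ref{limit}, with $u_0=x$.
Consider the factor by which $t_i^{m_i}\omega_i$ changes when one of its arguments is raised by one, and evaluate it at $q=1$ and $U=u$.
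Call it $\rho_i$ for the argument $k_i$, and $1/\rho'_{i-1}$ for the argument $k_{i-1}$.
For $g_i=T$ we get
\begin{equation}\label{rho}
\rho_i=\frac{au_i^2(1-u_{i-1}/u_i)}{t_i(1-u_i)^2},\qquad
\rho'_{i-1}=\frac{1-u_{i-1}/u_i}{t_i(1-u_{i-1})^2}.
\end{equation}
For $T^{-1}$, exchange $u_{i-1}$ with $u_i$ and $\rho_i$ with $\rho'_{i-1}$.
For $\tilde T^{\pm1}$, replace each $u$ by $x/u$ and each $\rho$ or $\rho'$ by $a/\rho$ or $a/\rho'$.
The first factor of \eqref{statesum} gives $\rho'_c=(1-au_c)/(1-u_c)$ in the same way.

Compare the summand of $F$ with the one obtained by raising $k_i$ alone.
After clearing denominators, the resulting identity holds for all integer paths, because $1/(q)_m=0$ for $m<0$.
Summing it and applying Lemma~\ref{limit}, we get
\begin{equation}\label{saddle}
\rho_i=\rho_i'\qquad(1\leq i\leq c),
\end{equation}
again with denominators cleared.

We check that no factor in these equations vanishes.
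The constant term of $u_i$ in $t$ is $x$.
For $i\geq1$, its coefficient of $t_1$ is a signed monomial times $(1-x)(1-ax)$.
So $u_i\neq1,x$ for $i\geq1$.
In particular $u_1\neq u_0$, and \eqref{saddle} gives $u_{i+1}\neq u_i$ by induction.
Thus every $\rho_i'$ is finite and nonzero.

Put $s_i=(1-u_i)^2\rho_i'$ and $\tilde s_i=a(1-x/u_i)^2/\rho_i'$.
These satisfy \eqref{surface}, and $\tilde s_0=0$.
By \eqref{rho} and \eqref{saddle}, they form the orbit of $s_0$.
The value of $\rho_c'$ gives \eqref{end}.
Since $u_1=x$ at $t_1=0$, formula \eqref{rho} shows that $s_0$ lies in the ideal $(\nu,\lambda)$ of $\Q[t][[\nu,\lambda]]$.
We may therefore put all $t_i=1$.
Equation \eqref{Dorbit} follows from the discussion before Definition~\ref{defD}.
\end{proof}

\section{The recursion near $(a,x)=(1,-1)$}
From now on all $t_i=1$, and a prime on a coordinate denotes its image under the map in question.
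In this section we make the recursion polynomial and solve it to first order at one point.

\subsection{Polynomial coordinates}
Define functions on the surface \eqref{surface} by
\[
H=\frac{1-s}{u}+au,\qquad G=H+ax\tilde H-2a(1+x),\qquad Z=uG,
\]
and define $\tilde H,\tilde G,\tilde Z$ by exchanging tildes.
Expanding \eqref{surface} gives
\begin{equation}\label{cubic}
Z+\tilde Z=xH\tilde H+1+a^2x^2-a(1+4x+x^2),\qquad Z\tilde Z=xG\tilde G.
\end{equation}
Along an orbit put $y_i=1/(\mu_1\cdots\mu_i)$ and $z_i=u_iy_i$.
We use $w=H_0$ as the parameter in place of $\sigma$.
The initial values are
\[
H_0=w,\qquad\tilde H_0=1+a,\qquad Z_0=xG_0,\qquad y_0=1,\qquad z_0=x.
\]

\begin{LEM}\label{polyrec}
The maps act as follows:
\begin{align*}
T&:\ H'=H,\quad Z'=\tilde Z,\quad G'=H\tilde Z-ax\tilde G,\quad(y',z')=(Hy-az,\ y),\\
\tilde T&:\ \tilde H'=\tilde H,\quad\tilde Z'=Z,\quad\tilde G'=\tilde HZ-axG,\quad(y',z')=(z/x,\ \tilde Hz-axy).
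\end{align*}
The letters $T^{-1}$ and $\tilde T^{-1}$ act by the inverse maps.
All these quantities along the orbit lie in $\Z[a^{\pm1},x^{\pm1}][w]$, and $\deg_wH_c\leq|\alpha|$.
\end{LEM}
\begin{proof}
For $T$, equation \eqref{map} gives $H'=H$ and $1/u'=H-au$.
Eliminating $\tilde s$ by \eqref{surface}, we find
\begin{align*}
(1-ax)^2-Z&=\bigl(1-ax-u(H-a-ax)\bigr)^2/s,\\
(1-ax)^2-\tilde Z&=a\bigl((1-ax)u+xH-1-x\bigr)^2/s.
\end{align*}
The first right-hand side at $(u',s')$ equals the second at $(u,s)$.
So $Z'=\tilde Z$, and $G'=Z'/u'=H\tilde Z-ax\tilde G$.
The case of $\tilde T$ is symmetric, and the rules for $(y,z)$ follow from \eqref{mu}.
By \eqref{cubic}, these maps and their inverses are polynomial over $\Z[a^{\pm1},x^{\pm1}]$.

We claim that $H_i,\tilde H_i,Z_i,\tilde Z_i$ have degrees at most
\[
|\alpha_i|,\qquad|\beta_i|,\qquad|\beta_i-\alpha_i|,\qquad|\beta_i+\alpha_i|.
\]
This holds for $i=0$.
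If the next letter is $T$, then $\alpha_i$ and $\beta_i+\alpha_i$ have the same sign.
Indeed, this is true at the start of a block, and $T$ preserves it.
So the rule for $G'$ gives
\[
\deg\tilde H_{i+1}\leq|\alpha_i|+|\beta_i+\alpha_i|=|\beta_i+2\alpha_i|,
\]
and \eqref{cubic} gives $\deg\tilde Z_{i+1}\leq|\beta_i+3\alpha_i|$.
The other three letters are symmetric.
\end{proof}

Define polynomials in $w$ by
\[
E=ax(\tilde H_c-2)+1-a,\qquad\Phi_1=H_c-1-a,
\]
\[
\Phi_2=(y_c-az_c)E-(1-a)(1-ax)^2y_c.
\]
Let $w^*\in\Q[[\nu,\lambda]]$ correspond to $\sigma^*$.
The two equations \eqref{end} can be rewritten as $H_c=1+a$ and $(1-au_c)E=(1-a)(1-ax)^2$.
Proposition~\ref{orbit} therefore says that
\begin{equation}\label{atw}
\Phi_1(w^*)=\Phi_2(w^*)=0,\qquad D_K=(y_c-az_c)(w^*).
\end{equation}

\subsection{The trigonometric solution}
At $(a,x)=(1,-1)$ the surface \eqref{cubic} is Cayley's cubic, on which such maps are known to be linearizable (see \cite{CL09}).
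Put
\begin{equation}\label{trig}
H=2\cos2\xi,\quad\tilde H=2\cos2\eta,\quad Z=4\sin^2(\eta-\xi),\quad\tilde Z=4\sin^2(\eta+\xi).
\end{equation}
This is a local parametrization unless both $2\xi$ and $2\eta$ lie in $\pi\Z$.
Write $w=2\cos2\theta$, so that the orbit starts at $(\xi,\eta)=(\theta,0)$.
By Lemma~\ref{polyrec} and the addition formulas, $T$ and $\tilde T$ act on $(\xi,\eta)$ by their matrices, and
\[
y=\frac{\sin(\eta+\xi)}{\sin\theta},\qquad z=\frac{\sin(\eta-\xi)}{\sin\theta}.
\]
The orbit ends at $(\alpha\theta,\beta\theta)$.
Hence, at $(1,-1)$,
\begin{equation}\label{special}
\begin{gathered}
\Phi_1=2\cos2\alpha\theta-2,\qquad E=4\sin^2\beta\theta,\qquad y_c=\frac{\sin(\alpha+\beta)\theta}{\sin\theta},\\
\Phi_2=\frac{8\sin\alpha\theta\,\cos\beta\theta\,\sin^2\beta\theta}{\sin\theta}.
\end{gathered}
\end{equation}
So $\Phi_1$ specializes to a monic polynomial of degree $|\alpha|$.
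Its roots are the numbers $2\cos2\theta$ with $\theta\in\frac{2\pi}{\alpha}\Z$.
We call the order of $e^{i\theta}$ the \emph{order} of the root.
Each of these roots is a simple root of $\Phi_2$, and $y_c$ does not vanish there.

\begin{LEM}\label{derivative}
Fix $x=-1$ and $\theta\in\frac{2\pi}{\alpha}\Z$.
Let $w(a)$ be the root of $\Phi_2$ with $w(1)=2\cos2\theta$.
\begin{enumerate}
\item If $w(1)=2$, then $\dfrac{dw}{da}(1)\in\dfrac{2(\alpha+\beta)}{\alpha\beta^2}+\dfrac1{\beta^2}\Z$.
\item Otherwise, $\dfrac{dw}{da}(1)=\cos2\theta-\dfrac{\sin2\theta}{\alpha}(\gamma\cot\theta-\cot\beta\theta)$.
\end{enumerate}
\end{LEM}
\begin{proof}
(1) At $w=2$ we have $y_c=\alpha+\beta$, $y_c-z_c=2\alpha$, $E=0$, $\partial_wE=-\beta^2$ and $\partial_aE\in\Z$.
Differentiating $\Phi_2=0$ gives
\[
2\alpha\Bigl(\partial_aE-\beta^2\frac{dw}{da}\Bigr)+4(\alpha+\beta)=0.
\]

(2) Put $a=e^{2\varepsilon}$, $H=e^{\varepsilon}X$, $\tilde H=e^{\varepsilon}Y$, $Z=aV$ and $\tilde Z=a\tilde V$.
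Then \eqref{cubic} becomes
\[
V+\tilde V=2+a+a^{-1}-XY,\qquad V\tilde V=X^2+Y^2-(a+a^{-1})XY.
\]
The map $T$ becomes $X'=X$, $V'=\tilde V$, $Y'=(a+a^{-1})X-Y-X\tilde V$, and $\tilde T$ is symmetric.
These formulas are independent of $\varepsilon$ modulo $\varepsilon^2$.
So, to first order, $(X,Y,V,\tilde V)$ is still given by \eqref{trig}, with $(\xi,\eta)$ depending on $\varepsilon$ and transforming linearly.
At both ends of the orbit we have $G\neq0$ and $y\neq0$, and so
\[
u=\frac ZG=\frac{V}{e^{-\varepsilon}X-e^{\varepsilon}Y}
\equiv\frac{\sin(\eta-\xi)}{\sin(\eta+\xi)}\bigl(1+\varepsilon\cot(\eta+\xi)\cot(\eta-\xi)\bigr).
\]
A dot will denote $d/d\varepsilon$ at $\varepsilon=0$.
The initial condition $u_0=-1$ gives $\dot\eta_0=-\frac12\cot\theta$.
At the other end,
\[
1-au_c\equiv\varepsilon\bigl(2\dot\xi_c\cot\beta\theta-2-\cot^2\beta\theta\bigr),
\]
while $\Phi_2=0$ gives $1-au_c\equiv-2\varepsilon/\sin^2\beta\theta$.
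Hence $\dot\xi_c=-\frac12\cot\beta\theta$.
Since $\dot\xi_c=\alpha\dot\xi_0+\gamma\dot\eta_0$, we get
\[
2\alpha\dot\xi_0=\gamma\cot\theta-\cot\beta\theta.
\]
Now differentiate $w=2e^{\varepsilon}\cos2\xi_0$.
\end{proof}

\section{Classification of $2$-bridge knots}
In this section we recover $\alpha$ and $\beta$ from the planar ratio.

\subsection{Conjugates of the planar ratio}
Let $\phi\in\Z[a^{\pm1},x^{\pm1}][w]$ be the irreducible polynomial with $\phi(w^*)=0$.
By \eqref{atw} and Gauss's lemma, it divides $\Phi_1$ and $\Phi_2$.
By the degree bound in Lemma~\ref{polyrec} and by \eqref{special}, the leading coefficient of $\Phi_1$ equals $1$ at $(1,-1)$.
So that of $\phi$ equals $\pm1$ there.
Since the roots of $\Phi_1$ at this point are simple roots of $\Phi_2$, we have
\begin{equation}\label{factor}
\phi|_{(1,-1)}=\pm\prod_{d\in\mathcal D}\psi_d(w).
\end{equation}
Here $\psi_d$ is the minimal polynomial of $2\cos(2\pi/d)$, and $\mathcal D$ is a set of positive divisors of $\alpha$.

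\begin{PROP}\label{omega}
The planar ratio determines the set
\[
\Omega_K=\{\,4\sin\theta\sin\beta\theta\mid\text{the order of }e^{i\theta}\text{ belongs to }\mathcal D\,\}.
\]
Moreover, $1\in\mathcal D$.
\end{PROP}
\begin{proof}
Put $B=(1-a)(1-ax)^2/D_K$.
By \eqref{atw}, $B=(E/y_c)(w^*)$.
Let $\mathcal O$ be the local ring of $\Q[a,x]$ at $(1,-1)$.
The ring $\mathcal O[w]/(\phi)$ is finite and free over $\mathcal O$.
The element $y_c$ is a unit in it, because $y_c$ vanishes at no root of \eqref{factor}.
So the characteristic polynomial of $E/y_c$ has coefficients in $\mathcal O$.
It is a power of the monic minimal polynomial of $B$ over $\Q(a,x)$, which therefore has coefficients in $\mathcal O$ too.
By \eqref{special}, the roots of this minimal polynomial at $(1,-1)$ form the set $\Omega_K$.

The series $D_K$ is not zero at $\lambda=0$, so $B$ lies in $\Q((\nu))[[\lambda]]$ and vanishes at $\lambda=0$.
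Hence the constant term of its minimal polynomial vanishes identically on $a=1$.
Thus $0\in\Omega_K$, and this forces $1\in\mathcal D$.
\end{proof}

\begin{LEM}\label{propagate}
Let $p^f$ be the exact power of a prime $p$ dividing $\alpha$, with $f\geq1$.
Let $d\in\mathcal D$ be prime to $p$.
If $d=1$ or $\beta\not\equiv\pm1\pmod d$, then $dp^f\in\mathcal D$.
\end{LEM}
\begin{proof}
Let $w_0=2\cos2\theta=\zeta+\zeta^{-1}$ be a root of order $d$, where $\zeta=e^{2i\theta}$.
Let $\mathfrak p$ be a prime of $\Q(\zeta)$ above $p$; it is unramified.
Put $x=-1$.
Since $\phi$ divides $\Phi_2$, the root $w(a)$ of Lemma~\ref{derivative} is a root of $\phi$.
So
\begin{equation}\label{implicit}
\frac{dw}{da}(1)=-\frac{\partial_a\phi(w_0)}{\partial_w\phi(w_0)},\qquad\partial_a\phi(w_0)\in\Z[\zeta].
\end{equation}
Roots of unity of order prime to $p$ remain distinct modulo $\mathfrak p$.
Therefore $\partial_w\psi_d(w_0)$ is a unit at $\mathfrak p$, and so is $\psi_{d'}(w_0)$ whenever the prime-to-$p$ part of $d'$ differs from $d$.
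For $j\geq1$, the polynomial $(S^{dp^j}-1)/(S^{dp^{j-1}}-1)$ takes the value $p$ at $S=\zeta$.
Hence $\ord_{\mathfrak p}\psi_{dp^j}(w_0)=1$.
By \eqref{factor},
\[
\ord_{\mathfrak p}\partial_w\phi(w_0)=\#\{\,1\leq j\leq f\mid dp^j\in\mathcal D\,\}.
\]
By \eqref{implicit}, it is enough to find one $\mathfrak p$ with $\ord_{\mathfrak p}\frac{dw}{da}(1)\leq-f$.

For $d=1$ this is immediate from Lemma~\ref{derivative}~(1).
Let $d>1$, and suppose that there is no such $\mathfrak p$.
Put $C(\zeta)=(\zeta+1)/(\zeta-1)$, so that $\cot\theta=iC(\zeta)$.
The numbers $\zeta\pm1$ are units above $p$.
So Lemma~\ref{derivative}~(2) gives
\[
C(\zeta^{\beta})\equiv\gamma\,C(\zeta)\pmod{p\,\Z_{(p)}[\zeta]}.
\]
Since $d$ is odd, we may apply the automorphism $\zeta\mapsto\zeta^2$.
It sends $C$ to $(C^2+1)/(2C)$.
Thus
\[
\frac{\gamma^2C^2+1}{2\gamma C}\equiv\gamma\,\frac{C^2+1}{2C},\qquad C=C(\zeta).
\]
Here $\gamma$ is prime to $p$, because $\alpha\delta-\beta\gamma=1$.
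It follows that $\gamma\equiv\pm1\pmod p$.
Then $C(\zeta^\beta)\equiv\pm C(\zeta)=C(\zeta^{\pm1})$, so $\zeta^\beta\equiv\zeta^{\pm1}$.
Hence $\beta\equiv\pm1\pmod d$, which contradicts the hypothesis.
\end{proof}

\begin{PROP}\label{divisors}
The set $\mathcal D$ contains every exact prime power divisor of $\alpha$.
If $|\alpha|\notin\mathcal D$, then $\beta\equiv\pm1$ modulo each of these prime powers.
\end{PROP}
\begin{proof}
The first claim is Lemma~\ref{propagate} with $d=1$.
Suppose that $\beta\not\equiv\pm1$ modulo one of these prime powers.
Then the same holds modulo all its multiples.
Starting from it, we adjoin the remaining prime powers one at a time by Lemma~\ref{propagate}, and obtain $|\alpha|\in\mathcal D$.
\end{proof}

\subsection{Recovering the knot}
The elements of $\Omega_K$ are, up to normalization, the Reidemeister torsions of the lens space that doubly covers $S^3$ with branch set $K$.
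They can be compared by an elementary argument.

\begin{LEM}\label{sine}
Let $\theta,\eta,\theta',\eta'$ have odd order in $\mathbb R/2\pi\Z$.
If $\sin\theta\sin\eta=\sin\theta'\sin\eta'\neq0$, then $(\theta',\eta')=\pm(\theta,\eta)$ or $\pm(\eta,\theta)$.
\end{LEM}
\begin{proof}
Put $c_\pm=2\cos(\eta\pm\theta)$ and $c'_\pm=2\cos(\eta'\pm\theta')$.
The hypothesis says that $c_-+c'_+=c'_-+c_+$ and $c_-\neq c_+$.
The automorphism that squares roots of unity of odd order sends each of these four numbers $c$ to $c^2-2$.
So the two pairs also have the same sum of squares, and $\{c_-,c'_+\}=\{c'_-,c_+\}$.
Hence $c'_-=c_-$ and $c'_+=c_+$.
Thus $\eta'-\theta'=\pm(\eta-\theta)$ and $\eta'+\theta'=\pm(\eta+\theta)$.
The claim follows, because angles of odd order can be halved uniquely among such angles.
\end{proof}

\begin{THM}\label{main}
If two $2$-bridge knots $K$ and $K'$ satisfy $D_K=D_{K'}$, then they are isotopic.
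\end{THM}
\begin{proof}
By Proposition~\ref{omega}, $\Omega_K=\Omega_{K'}$.
Let $d\in\mathcal D$ with $d>1$, and let $\theta$ have order $d$.
Then $\sin\theta\sin\beta\theta=\sin\theta'\sin\beta'\theta'\neq0$ for some $\theta'$ whose order lies in $\mathcal D'$.
By Lemma~\ref{sine}, $\theta'$ also has order $d$, and
\begin{equation}\label{congruence}
\beta'\equiv\beta^{\pm1}\pmod d.
\end{equation}
By symmetry, $\mathcal D=\mathcal D'$.
Proposition~\ref{divisors} shows that $|\alpha|$ is the least common multiple of $\mathcal D$.
Since $\alpha\equiv\alpha'\equiv1\pmod4$, we get $\alpha=\alpha'$.

If $|\alpha|\in\mathcal D$, then \eqref{congruence} holds modulo $\alpha$.
Otherwise, $\beta\equiv\beta^{-1}$ modulo each exact prime power divisor of $\alpha$, and all these divisors lie in $\mathcal D$.
Then \eqref{congruence} gives $\beta'\equiv\beta\pmod\alpha$.
In both cases Lemma~\ref{schubert} applies.
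\end{proof}

\begin{proof}[Proof of the theorem in the introduction]
The coefficients of $P_K(n,N)$ are polynomials in $n$ and $N$.
So the one-row colored Jones polynomials determine $P_K(n,N)$, and hence $D_K$.
Theorem~\ref{main} gives the first statement.
The second follows, because the coefficients of $P_n(K;e^{N\hbar},e^{\hbar})$ are finite type invariants.
\end{proof}

\begin{RMK}
For the trefoil $\tilde TT$ we have $(\alpha,\beta,\gamma)=(-3,2,-2)$.
At $x=-1$ the recursion gives the equation $r^2-2r-1=a(r-1)$, where $r=w+a$.
Its roots at $a=1$ are $w=2$ and $w=-1$, with derivatives $-1/3$ and $-2/3$, in agreement with Lemma~\ref{derivative}.
Here $\mathcal D=\{1,3\}$ and $\Omega_K=\{0,-3\}$.
For the mirror image, $\Omega_K=\{0,3\}$.
\end{RMK}

\begin{RMK}
The argument needs infinitely many values of $N$, since it differentiates with respect to $a$.
It also uses the fact that the determinant is odd.
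It does not decide whether the $\mathfrak{sl}_2$ colored Jones polynomials alone classify $2$-bridge knots, and it does not cover links with two components.
\end{RMK}

\end{document}
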